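\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{defis}[thm]{Definitions}
\newtheorem{rem}[thm]{Remark}
\newtheorem{sit}[thm]{}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fr}{{\mathfrak r}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}

\title[Birational transformations of threefolds]{Birational transformations of threefolds\\ in arbitrary characteristic}
\author{Claude}
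\date{Autonomous unpublished manuscript}
\thanks{{\it Mathematics Subject Classification}: 14E05, 14J30, 14G17, 14M25.\\
{\it Key words}: strong factorization, toroidalization, positive characteristic, inner and outer blowups}

\begin{document}

\begin{abstract}
We prove the strong factorization conjecture for smooth projective threefolds over an algebraically closed field of any characteristic: every birational map is a sequence of blowups with smooth centers followed by a sequence of blowdowns with smooth centers. Our central result is that such a map becomes toroidal after smooth blowups on both sides. The toroidal case is then settled by the recent theorem of Tschinkel and Zhang on three-dimensional fans.
\end{abstract}

\maketitle

{\footnotesize \tableofcontents}

\section{Introduction}

Any two normal crossing completions of a smooth surface have a common iterated blowup. For this reason the passage from one to the other can be studied through inner and outer blowups of weighted graphs, as Flenner, Kaliman and Zaidenberg do in \cite{FKZ}. In higher dimensions the corresponding statement is the strong factorization conjecture of Hironaka and Abhyankar, see \cite[Conjecture 0.2.1]{AKMW}. In characteristic zero its weak form, which allows blowups and blowdowns in any order, was proved in \cite{AKMW, Wl}. Also in characteristic zero, Cutkosky \cite{Cu1} reduced the conjecture for threefolds to its toric case, known as Oda's conjecture. Tschinkel and Zhang \cite{TZ} have just proved the latter in dimension three.

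The geometric parts of these proofs do not carry over to positive characteristic. The proofs of weak factorization for a threefold use resolution of singularities in dimension four, cf.\ \cite{AT}. Toroidalization of dominant morphisms is false in characteristic $p$, even locally and for surfaces \cite{Cu2}.

In this paper we show that {\em birational} maps of threefolds can nevertheless be toroidalized in every characteristic (Theorem \ref{main} and Corollary \ref{toroidal}). Together with \cite{TZ} this proves the strong factorization conjecture for smooth projective threefolds over any algebraically closed field (Theorem \ref{strong}). The centers can be taken to avoid any given open set on which the map is an isomorphism.

Let us compare the method with that of \cite{Cu1}, where the morphism is brought into a list of local normal forms. We use no such forms. The two threefolds blow up curves in turn, each principalizing the ideals blown up by the other, and the problem is to show that this stops. Birationality enters through Abhyankar's theorem \cite{Ab} that a divisor lying over a curve is ruled. The curves to be blown up turn out to be components of fibres of these rulings. They are therefore smooth, and the initial form of a volume form restricts how they can cross. This leads to a positive integer, the {\em weight} of a curve, which cannot increase along a valuation (Proposition \ref{weights}). It is the product of a multiplicity and a ramification exponent; the second factor compensates for the jumps of the first in characteristic $p$. Besides resolution of embedded surfaces, we use two classical devices: Hironaka's polygon \cite{Hi} and Zariski's compactness argument.

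The facts on rulings that we need are proved in the Appendix.

\section{Completions of a threefold}

\subsection{Generalities}
Throughout, $k$ is an algebraically closed field and $U$ is a smooth quasi-projective threefold over $k$ with function field $K$. We use the following two results on a smooth projective threefold $W$.

\begin{enumerate}[(R1)]
\item A nonzero ideal becomes invertible after blowups with smooth centers lying over its zero set \cite[Proposition 4.4]{CP}.
\item Let $D\subset W$ be a simple normal crossing (SNC) divisor and $T$ a reduced surface with no component in $D$. Then the preimage of $D\cup T$ becomes an SNC divisor after blowups with smooth centers lying over ${\rm Sing}\,T\cup(T\cap D)$. Each center has normal crossings with the union of the preimage of $D$ and the exceptional divisors \cite{CJS}.
\end{enumerate}

\begin{defis}
A {\em model} is a smooth projective threefold $X\supset U$ whose boundary $D=X\setminus U$ is an SNC divisor. A {\em monomial} at a point of $X$ is a rational function whose divisor near that point is supported on $D$. An ideal is {\em monomial} if it is locally generated by monomials.

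Extending the terminology of \cite{FKZ}, we call a blowup {\em inner} if its center is a stratum of $D$. We call it {\em outer} if its center is any other smooth curve in $D$ having normal crossings with $D$. A {\em subdivision} of $X$ is a model obtained by inner blowups, and an {\em expansion} is one obtained by inner and outer blowups. We write $Y\ge X$ if the identity of $U$ extends to a morphism from a subdivision of $Y$ to $X$.
\end{defis}

The monomial valuations at the strata of $D$ form a cone complex $\Sigma_X$, and inner blowups correspond to its smooth star subdivisions \cite{KKMS}. Every rational polyhedral subdivision of $\Sigma_X$ is refined by a sequence of these, and every monomial ideal becomes invertible on a subdivision \cite{Go}. So the relation $\ge$ is transitive and is not affected by subdivisions.

A {\em vertex} of $X$ is a boundary component $G$ of some subdivision; we identify it with its valuation. An {\em edge} is a two-dimensional cone of $\Sigma_X$. The {\em interior} of $G$ is the complement in $G$ of the other boundary components. It is not changed by further subdivisions.

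A {\em free point} of $X$ is the local ring $R$, on a subdivision, of a closed point in the interior of a vertex. When we list regular parameters of $R$, the first one is always an equation of the boundary. If $Y\ge X$, then every free point of $Y$ dominates a unique free point of $X$. In particular each vertex of $Y$ {\em lies over} a unique vertex of $X$.

\subsection{Elementary ideals}

\begin{defi}
An ideal $\fc$ on a model $X$ is {\em elementary} if at each point of its zero set it has the form $(z,m)$, where $m$ is a monomial and $z$, together with the equations of the boundary components, is part of a regular system of parameters.
\end{defi}

The components of the zero set are centers of outer blowups. If we blow up one of them and divide $\fc$ by the exceptional divisor, we get an elementary ideal with smaller exponents. Repeating this, in any order, we arrive at an expansion $X[\fc]$ on which $\fc$ is generated by a monomial. Up to monomial factors, the successive centers are defined by sums of $\fc$ and a monomial ideal. Hence
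\begin{equation}\label{dom}
Y\ge X \text{ and } \fc \text{ is monomial on a subdivision of } Y
\ \Longrightarrow\ Y\ge X[\fc].
\end{equation}

\begin{sit}\label{points}
Let $S$ be a free point with parameters $(\tau,z,w)$, and let $C=\{\tau=z=0\}$. For a rational number $\lambda=b/a\ge0$ in lowest terms, let $H_\lambda$ be the monomial valuation with values $1,\lambda,0$ on $\tau,z,w$. For $c\in k$ let $S_{\lambda,c}$ be the localization of
$$S[z^i\tau^{-j}: i\ge 0,\ j\le i\lambda]$$
at the closed point $\tau=w=0$, $z^a/\tau^b=c$. If $\lambda=0$ we only allow $c=0$. We write $S_\lambda=S_{\lambda,0}$, so that $S_0=S$.

We call all these rings {\em points}. A point is normal and $\mathbb Q$-factorial. It has exactly one prime divisor outside $U$, namely $H_\lambda$, which we call {\em its divisor}. It is singular only if $c=0$ and $\lambda\notin\Z$; otherwise it is again called free. If $\fc S=(z,\tau^\rho)$ with $\rho>0$, then the free points of $X[\fc]$ over $S$ are
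\begin{equation}\label{free}
S_{\lambda,c}\quad (0<\lambda\le\rho,\ c\ne0)\qquad\text{and}\qquad S_\rho .
\end{equation}
\end{sit}

\begin{sit}\label{graded}
For a divisorial valuation $H$ we let $K_H$ be the fraction field of the graded ring $\gr_HK$, and we write $\bar h$ for the initial form of $h\in K$. For $H=H_\lambda$ we have
$$K_H=F(\bar z),\qquad\text{where}\quad F=k(C)(\bar\tau).$$
To a point $\cO=S_{\lambda,c}$ we attach the localization $A(\cO)$ of $(\gr_H\cO)[\bar\tau^{-1}]$ at its largest homogeneous prime. Explicitly, this is the localization of $(S/(\tau,z))[\bar\tau^{\pm1},\bar z]$ at $(\bar w,\bar z)$ if $c=0$, and at $(\bar w,\bar z^a-c\bar\tau^b)$ otherwise. It is a regular local ring of dimension two.

The prime divisor $(\bar z)$ of $A(S_\lambda)$ is called the {\em axis}. Its residue field is $F$. The prime divisor $(\bar w)$ is called {\em vertical}, and the homogeneous prime divisors that dominate $C$ are called {\em horizontal}.

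The {\em center} of a homogeneous prime divisor $P$ of $A(\cO)$ on a subring of $\cO$ is the prime ideal of all $h$ with $H(h)>0$ or $\bar h\in P$.
\end{sit}

\subsection{Rulings}

\begin{sit}\label{tri}
Let a point $\cO$ with divisor $H$ dominate a free point $R$ with parameters $(\theta,x,y)$. Write $\sigma=H(x)/H(\theta)=b/a$ in lowest terms, and put $f=x^a/\theta^b$. By normality $f\in\cO$. If $c$ is its value at the closed point, then $\cO$ dominates $R_{\sigma,c}$. Note that $c=0$ if and only if $\bar x$ is a non-unit of $A(\cO)$. The center of $H$ on $R_{\sigma,c}$ is
\begin{center}
(i) a divisor,\qquad (ii) a curve,\qquad or\qquad (iii) the closed point.
\end{center}

In case (i) the birational map has no exceptional divisor. As the target is $\mathbb Q$-factorial, purity of the exceptional locus gives $\cO=R_{\sigma,c}$. If this point is singular, then $c=0$ and $\bar x$ generates the axis. In case (iii) the function $\bar f$ is constant.

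In case (ii) we say that $\cO$ is {\em ruled}. Let $L$ be the algebraic closure in $K_H$ of the field generated by $\bar\theta$ and the function field of the curve. It has transcendence degree two, and it contains $\bar x$ and the initial forms of all elements of $R_{\sigma,c}$ of value zero. The ring $V=A(\cO)\cap L$ is a discrete valuation ring. We call the divisor of a uniformizer of $V$ in $A(\cO)$ the {\em fibre}, and its components the {\em branches}. The center of a branch on $R_{\sigma,c}$ is the closed point.
\end{sit}

The {\em exponent} of a non-constant element of a function field is the largest $n$ for which it is an $n$-th power. The next two results are proved in the Appendix.

\begin{prop}\label{fibre}
Suppose that $\cO$ is ruled.
\begin{enumerate}[(a)]
\item The fibre has either one smooth branch, or two smooth branches that meet transversally. In the second case the branches have different multiplicities, and $\bar\theta$ has the same exponent in both of their residue fields as in the residue field of $A(\cO)$.
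\item Let $\cO=S_\lambda$ with $\lambda\notin\Z$. Then every branch other than the axis is transversal to the axis.
\end{enumerate}
\end{prop}

\begin{lem}\label{degree}
Let $S_\lambda$ dominate $R$, where $\lambda\notin\Z$. Suppose that $\bar\theta$ lies in $F$ and has exponent $n$ there. Suppose also that $\bar x\in F[\bar z]$ has degree $i\ge1$ and that its constant term $c_0$ is algebraically independent of $\bar\theta$. Then
$$[F:k(\bar\theta,c_0)]\le ni/2 .$$
\end{lem}

\subsection{Reduction steps}\label{red}
In this subsection $Y\ge X$, and $\fa$ is an elementary ideal on $X$. We make $\fa$ monomial by expanding $Y$.

\begin{sit}\label{base}
Subdivide $Y$ so that it maps to $X$ and the value of $\fa$ is linear on each cone of $\Sigma_Y$. Then $\fa\cO_Y$ is the product of an invertible monomial ideal and a {\em residual ideal} $\fr$ that vanishes on no stratum. The curves in the zero set of $\fr$, on $Y$ or on any subdivision, are the {\em base curves}. The {\em multiplicity} of a base curve $C$ in a vertex $G$ is the order of $\fr|_G$ along $C$.

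Over a triple point there are no base curves. Over a double curve, the base curves are the fibres over the finitely many zeros $q$ of $\fr$ on that curve, and their multiplicity is the order of the zero. So there is a greatest multiplicity $\delta$. We put $\delta=0$ if $\fa$ is monomial on $Y$.

Let $S$ be a free point of $Y$ on a base curve. It dominates a free point $R$ of $X$ with $\fa R=(x,\theta^e)$. In the notation of \ref{tri} we have $\sigma<e$ and $c=0$, so there are two possibilities.

$\diamond$ In case (i), $S=R_\sigma$. There is one base curve through $S$. It is smooth, has multiplicity one, and is not contracted to the closed point of $R$.

$\diamond$ In case (ii), the base curves through $S$ correspond to the branches $P$ of the fibre, and their multiplicities are $\ord_P\bar x$. They are contracted to the closed point of $R$. By Proposition \ref{fibre}(a) they are smooth, there are at most two, and their multiplicities differ.
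\end{sit}

Let $C$ be a base curve of multiplicity $\delta$. For parameters $(\tau,z)$ at its generic point, let $r(z)$ be the largest $\lambda$ with $H_\lambda(\fr)=\delta\lambda$. These numbers are positive and lie in $\frac1{\delta!}\Z$. They are bounded, because $\fr$ contains a power of $\tau$. Let $r(C)$ be their maximum. Two maximizing parameters agree, up to a unit, modulo $\tau^{\lceil r(C)\rceil}$. So the primary ideal with generic stalk
$$(z,\tau^{\lceil r(C)\rceil})$$
is well defined. The {\em step ideal} $\fc$ of $Y$ is the intersection of these primary ideals, taken over all base curves of multiplicity $\delta$ that lie on $Y$ itself.

\begin{lem}\label{step}
The step ideal is elementary. After a subdivision, the following holds at each point $q$ where its zero set meets a double curve $\{u=v=0\}$. There are a third parameter $z$ and a linear function $r$ on the edge such that, for every vertex $G$ of the open edge, the base curve $C\subset G$ over $q$ satisfies $r(C)=r(z)=r(G)$. On every further subdivision, the step ideal at a point over $q$ is generated by $z$ and by the monomial whose orders along the boundary components $G$ are $\lceil r(G)\rceil$.
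\end{lem}

\begin{proof}
First let $S$ be a free point on $C$, and choose $z\in S$ with $C=\{\tau=z=0\}$. Suppose that $r(z)<r(C)$. Then $r(z)$ is an integer, and the initial form of $x$ at $H_{r(z)}$ is $c_\delta(\bar z-s\bar\tau^{r(z)})^\delta$ with $s\in k(C)$. Its coefficients are regular at our point. The order of $c_\delta$ there is zero or is the multiplicity of the other base curve, so it is less than $\delta$. Hence $s$ is regular, and $z$ can be improved inside $S$. After finitely many improvements, $\fc S=(z,\tau^{\lceil r(C)\rceil})$. This argument only uses that $C$ has the greatest multiplicity at $S$.

Now let $q$ be a zero of order $\delta$ on a double curve. Every point where a base curve of multiplicity $\delta$ meets a double curve is of this kind. In the completion at $q$ we have $\fr=(g,m')$, where $m'$ is a monomial and $g=z^\delta+\sum g_j(u,v)z^{\delta-j}$. Consider the Newton polygon spanned by the exponents of the $g_j$ divided by $j$, and by the exponent of $m'$ divided by $\delta$. Following Hironaka \cite{Hi}, replace $z$ formally by $z-s(u,v)$ so that at no vertex of the polygon is the initial ideal generated by the $\delta$-th power of a linear form.

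Let $r$ be the support function of this polygon. A $\delta$-th power remains one on passing to initial forms. So for a vertex $G$ of the closed edge there is a base curve $C\subset G$ of multiplicity $\delta$ over $q$ or through $q$ exactly when $r(G)>0$. It is then cut out by $z$, and $z$ cannot be improved at $G$. Conversely, a parameter in $K$ with a smaller value than $r(G)$ can be improved within $K$, because a $\delta$-fold root defined over a completion of $k(C)$ is defined over $k(C)$. Thus $r(C)=r(G)$, and the completion of $\fc$ has the stated form. It follows that $\fc$ is elementary.

Finally, subdivide so that $r$ is linear on edges, and replace $z$ by an algebraic generator of $\fc$. This changes $z$ only by a unit factor and by a multiple of a monomial of value at least $r$.
\end{proof}

A model $Y$ as in the lemma is called {\em prepared}. Let $\fc=(z,m_q)$ at $q$. The {\em wing} $W_q$ is the set of monomial valuations $H$ in $(u,v,z)$ with $H(u),H(v)>0$ and $0<H(z)\le H(m_q)$. It projects to the open edge, and all its initial forms lie in $k(\bar u,\bar v,\bar z)$.

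\begin{defi}\label{adapted}
A subdivision of a prepared model is {\em adapted} at $q$ to a pair $(x,m)$ of rational functions if the following holds over each of its open edges. The wing is cut by finitely many disjoint graphs of linear functions. On each graph, and on each sector between them, the forms $\bar x$, $\bar m$ and the sign of $H(x)-H(m)$ are constant.

A {\em reduction step} for $\fa$ consists in passing to a subdivision $Y'$ that is adapted at every $q$ to local generators $(x,m)$ of $\fa$, and then to $Y'[\fc]$, where $\fc$ is the step ideal of $Y'$.
\end{defi}

Projecting the rays of the Newton fans to the edge, one sees that every sufficiently fine subdivision is adapted to any given finite set of pairs.

\begin{sit}\label{zoom}
The following computation will be used twice. Let $S_{\lambda_0}$ be ruled over $R$. Suppose that $H_{\lambda_0}(x)<H_{\lambda_0}(\theta^e)$ and that $\bar x$ has order $i\ge1$ along the axis. Let $l\ge0$ be its order along the other branch, with $l=0$ if there is none.

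The {\em next level} $\lambda_1$ is the least $\lambda>\lambda_0$ at which either $\bar x$ has more than one term as a polynomial in $\bar z$, or $H_\lambda(x)=H_\lambda(\theta^e)$. Expanding $x$ in powers of $z$ and $\tau$, we get for $\lambda_0<\lambda\le\lambda_1$
\begin{equation}\label{poly}
\bar x=c_i\bar z^i+\dots+c_0\in F[\bar z],\qquad \ord_{\bar w}c_j\ge0,\qquad \ord_{\bar w}c_i=l .
\end{equation}
The last equality holds because the branches are transversal. If $\lambda<\lambda_1$, only the top term is present. If $c_0\neq 0$ at $\lambda_1$, then $\bar x=c_0$ for all $\lambda>\lambda_1$.

For every $\lambda>\lambda_0$ the center of $H_\lambda$ on $R$ is the closed point, and $\bar\theta$ is one and the same element of $F$, namely its restriction to the axis. The points $S_{\lambda,c}$ with $\lambda_0<\lambda\le\lambda_1$ are therefore ruled. We let $n$ be the exponent of $\bar\theta$ in $F$, and $n_0$ its exponent in the residue field $k(\bar\tau)$ of $A(S_{\lambda_0})$. Clearly $n\le n_0$.
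\end{sit}

\begin{prop}\label{reduction}
A reduction step decreases $\delta$. Thus any sequence of reduction steps for $\fa$ ends with a model $Y\ge X[\fa]$.
\end{prop}

\begin{proof}
All base curves of multiplicity $\delta$ are removed from the interiors of the old vertices. The new vertices are the valuations $H_\lambda$, $0<\lambda\le\rho$, where $(z,\tau^\rho)$ is the step ideal at a free point $S$ of such a curve $C$. If $\delta=1$, then $\fc=\fr$ and we are done. So let $\delta\ge2$. Then $S$ is ruled, and we apply \ref{zoom} with $\lambda_0=0$, $i=\delta$, $l<\delta$ and $\lambda_1=r(C)$.

For $\lambda<r(C)$ the axis is not in the interior of $H_\lambda$. For $\lambda=r(C)$, either $H_\lambda(x)=H_\lambda(\theta^e)$ and there are no base curves from this level on, or the polynomial \eqref{poly} has no $\delta$-fold root. For larger $\lambda$ it has degree less than $\delta$. So all horizontal base curves have multiplicity less than $\delta$.

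If $C$ lies in a vertex of an open edge of $Y'$, then by adaptedness the coefficients of $\bar x$ are monomials in $\bar u,\bar v$. In this case there are no vertical base curves.

Otherwise $\rho=\lceil r(C)\rceil$. Up to the level $\lambda_1$, vertical base curves have multiplicity at most $l$. Suppose that $\lambda_1<\rho$ and that there are base curves beyond $\lambda_1$. If $c_0=0$, we start \ref{zoom} again at $\lambda_1$, now with $i,l<\delta$. If $c_0\ne0$, the remaining multiplicities equal $\ord_{\bar w}c_0>0$. Since $r(C)\le\lambda_1<\lceil r(C)\rceil$, we have $\lambda_1\notin\Z$, and Lemma \ref{degree} gives
$$n_0\ord_{\bar w}c_0\le[F:k(\bar\theta,c_0)]\le n\delta/2 .$$
Hence $\ord_{\bar w}c_0<\delta$. The last assertion follows from \eqref{dom}.
\end{proof}

\begin{cor}\label{dominate}
For any two models $X$ and $Y$ there is an expansion $Y'$ of $Y$ with $Y'\ge X$.
\end{cor}

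\begin{proof}
The graph of $Y\dashrightarrow X$ is the blowup of an ideal $I$ that contains a power $M$ of the ideal of the boundary. By Bertini's theorem, $I$ is a sum of invertible ideals $I_j$ whose zero divisors are smooth on $U$. By (R2) and a subdivision, $I_1+M$ becomes the product of a monomial ideal and an elementary one, and we blow up the latter. Treating all $I_j$ in turn and subdividing, we get a sequence of models $W_N\to\dots\to W_0=Y$ such that $W_N$ maps to $X$. Its centers lie in the boundary and have normal crossings with it.

Suppose that we have an expansion $Y'\ge W_j$. If the next center is a stratum, then $Y'\ge W_{j+1}$. If it is another curve, we apply Proposition \ref{reduction} to its ideal. If it is another closed point $p$, then near $p$ its ideal is the sum of a monomial ideal and the ideals of one or two general curves through $p$ in a boundary component. These ideals are elementary, and we apply Proposition \ref{reduction} to each of them. In all cases we obtain an expansion of $Y$ that is $\ge W_{j+1}$.
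\end{proof}

\section{Birational transformations of completions}

This section is devoted to the following theorem and its consequences.

\begin{thm}\label{main}
Any two models of $U$ have expansions $X$ and $Y$ with $X\ge Y$ and $Y\ge X$.
\end{thm}

In Subsection 3.1 we describe an algorithm. In Subsection 3.2 we follow it along a valuation, and in Subsection 3.3 we deduce that it stops.

\subsection{The algorithm}

\begin{sit}\label{alg}
Call the second model $Y_0$. By Corollary \ref{dominate} the first one has an expansion $X\ge Y_0$, and $Y_0$ has an expansion $Y\ge X$. We record the history of $Y$ as a sequence
$$Y_0,\ Y_1,\ \dots,\ Y_N=Y,$$
where, up to subdivisions, $Y_j=Y_{j-1}[\fb_j]$ for an elementary ideal $\fb_j$. If $X\ge Y$, we stop. Otherwise we perform the following {\em stage}.

$\diamond$ Let $j$ be the least index with $X\not\ge Y_j$. Apply to $X$ one reduction step for $\fb_j$. We call it an {\em $X$-step}, and we denote its step ideal by $\fa$.

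$\diamond$ Apply to $Y$ reduction steps for $\fa$, called {\em $Y$-steps}, until $Y\ge X[\fa]$. Append them to the history.

Then we repeat. By Proposition \ref{reduction}, for each fixed $j$ we eventually have $X\ge Y_j$. The subdivisions used in the steps must be fine enough, in the sense of \ref{condX} and \ref{condY} below.
\end{sit}

\begin{sit}\label{condX}
{\em The condition on an $X$-step.} Take a prepared subdivision $X^\flat$ of $X$, with step ideal $\fa^\flat$. Take a subdivision $Y^\flat$ of $Y$ that maps to $X^\flat$ and on whose cones the value of $\fa^\flat$ is linear. We perform the step on a subdivision $X'$ of $X^\flat$ such that every boundary component of $Y^\flat$ lies over a boundary component of $X'$.
\end{sit}

\begin{lem}\label{core}
Let a free point $S$ of $Y$ dominate a free point $R$ of $X$. Suppose that the divisor of $S$, or a base curve of $\fa$ through $S$, is contracted to the closed point of $R$. Then the divisor of $R$ is a boundary component of $X'$.
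\end{lem}

\begin{proof}
Suppose that it is not. Then the divisor $G$ of $S$ is interior to a cone of $\Sigma_{Y^\flat}$ whose image in $\Sigma_{X^\flat}$ has dimension at least two. So some monomial of $X^\flat$ is a unit of $R$ and restricts to a non-constant character on the fibres of $G$ over the corresponding stratum. In particular $G$ is not contracted to the closed point of $R$. By Lemma \ref{step} a base curve of $\fa$ is also a base curve of $\fa^\flat$. It is therefore one of these fibres and is not contracted either.
\end{proof}

\begin{sit}\label{condY}
{\em The condition on a $Y$-step.} A $Y$-step has to be adapted to certain future $X$-steps, and these can be listed in advance. Let $Y=Y_N$ be prepared for $\fa$, and let $W_q$ be a wing. We impose a condition at $q$ only if $\cO_{Y,q}$ dominates a free point $R^0$ of $X$.

We construct a tree of free points with root $R^0$. Some nodes $R$ carry an ideal $\fa_R=(x,\theta^e)$, with generators fixed once and for all. The root carries $\fa R^0$. The children of a node with an ideal are those free points \eqref{free} of its blowup whose closed point is the center of a divisorial valuation in $W_q$. Let $R$ be a node other than the root. If it dominates a free point of $Y_N$, it carries no ideal. Otherwise take the least $j$ such that $R$ dominates no free point of $Y_j$, and take the base curve of $\fb_j$ of greatest multiplicity at $R$. We let $\fa_R$ be the ideal attached to this curve in the first paragraph of the proof of Lemma \ref{step}.

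We require the subdivision to be adapted at $q$ to all the pairs $(x,\theta^e)$ in the tree. This is possible by the next lemma.
\end{sit}

\begin{lem}
The tree is finite.
\end{lem}

\begin{proof}
A child of $R$ is either $R_e$, or is determined by a relation $\bar x^a=c\bar\theta^b$ between initial forms at a valuation of $W_q$. A rational function has only finitely many initial forms on $W_q$. So each node has finitely many children.

The equation $\theta^0$ of the boundary at the root is a unit times $u^\alpha v^\beta$, with $\alpha,\beta>0$. Normalize $H\in W_q$ by $H(\theta^0)=1$. The log discrepancy of $H$ with respect to $(R^0,\theta^0)$ is the sum of $H(z)$ and the value of a fixed monomial in $u,v$. It is therefore bounded on $W_q$.

Let $H$ be centered at the closed point of a node with boundary equation $\theta$. There $\theta^0$ is a unit times $\theta^d$ for some $d$. So $\bar u^\alpha\bar v^\beta$ is a $d$-th power, and $H(\theta)=1/d\ge1/\alpha$. Passing from a node $R$ to a child lowers the log discrepancy by $H(\fa_R)$, and hence by at least $1/\alpha$. As log discrepancies are non-negative, the depth of the tree is bounded.
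\end{proof}

The following lemma is the place where the history of $Y$ is used.

\begin{lem}\label{divides}
Consider an $X$-step, and let $R$ be a free point in the interior of a boundary component of $X'$, with $\fa R=(x,\theta^e)$. Let $\cO$ be a point with divisor $H$ that is ruled over $R$, with $\sigma<e$ and $c=0$. Suppose that $\cO$ dominates a free point of some $Y_t$ in the history, and that the center of some branch on this free point is a curve. Then $\bar x$ divides $\bar g$ in $A(\cO)$ for every $g\in\fm_R$ with $H(g)=0$.
\end{lem}

\begin{proof}
The inclusion $R_\sigma\subset\cO$ respects the filtrations, up to scaling. So it induces a local homomorphism $A(R_\sigma)\to A(\cO)$. Its kernel $\fp$ does not contain $\bar x$. It suffices to show that $\fp$ defines a smooth curve transversal to the axis $(\bar x)$, for then $\bar x$ generates the maximal ideal of $A(R_\sigma)/\fp$.

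The branches of $\cO$ are centered at the closed point of $R_\sigma$. Hence $R_\sigma$ dominates no free point of $Y_t$. Let $j\le t$ be the least index with this property; then $j\ge1$ because $X\ge Y_0$. Let $T$ be the free point of $Y_{j-1}$ dominated by $R_\sigma$, and write $\fb_jT=(h,m)$. Apply \ref{tri} to $R_\sigma$ over $T$. By the choice of $j$, the value of $h$ along the divisor of $R_\sigma$ is less than that of $m$, and $\bar h$ is a non-unit of $A(R_\sigma)$. If $\bar h\notin\fp$, both statements also hold at $\cO$. This is impossible, since $\fb_j\cO$ is generated by a monomial. Thus $\fp$ is a component of $\{\bar h=0\}$ other than the axis.

If $\sigma\notin\Z$, case (i) of \ref{tri} is excluded, since there $\bar h$ would generate the axis. So $R_\sigma$ is ruled over $T$, and Proposition \ref{fibre}(b) applies.

Now let $\sigma\in\Z$. We have $e=\lceil r(C)\rceil$ for the base curve $C$ of the $X$-step, so $\sigma<r(C)$. Hence $\fb_j$ is the ideal which this $X$-step reduces, and $\bar h$ vanishes on the axis too. So $\{\bar h=0\}$ has two components. Again case (i) is excluded, and Proposition \ref{fibre}(a) applies.
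\end{proof}

\subsection{Weights along a valuation}

\begin{sit}\label{val}
Let $\cU_s$ be the set of valuations of $K/k$ at whose center the map from some subdivision of $X$ to $Y$ is regular after stage $s$. It is open in the Zariski--Riemann space. We say that a step {\em meets} a valuation $\nu$ if the center of $\nu$ lies in the zero set of the step ideal. The zero set of a step ideal lies in that of the residual ideal. So if $\nu\in\cU_s$, no later step meets $\nu$. Thus $\cU_s\subset\cU_{s+1}$.

The {\em rank} of $\nu$ on a model is the rank of the group of values of the monomials at its center. If it is one, then $\nu$ is centered in the interior of a vertex. If in addition $\nu$ has residue field $k$, we denote the corresponding free point by $X(\nu)$, respectively $Y(\nu)$.

In this subsection we assume that $\nu$ has residue field $k$, that it lies in no $\cU_s$, and that it has rank one on all the models that occur.

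Let an $X$-step meet $\nu$, and let $R=X(\nu)$ before the step, with $\fa R=(x,\theta^e)$. Then
\begin{equation}\label{noteq}
\text{case (i) of \ref{tri}, with $\sigma\le e$, never occurs for $Y(\nu)$ over $R$.}
\end{equation}
Indeed, suppose that $Y(\nu)=R_{\sigma,c}$. Either this is already a free point of $X[\fa]$, or the residual ideal is $(x/\theta^\sigma,\theta^{e-\sigma})$ and the next $Y$-step meeting $\nu$ blows up exactly this ideal. In both cases $Y(\nu)=X(\nu)$ at the end of the stage, contrary to our assumption.
\end{sit}

\begin{defi}
Let $\cO$ be ruled over $R$, and let $\bar g$ be a non-unit of $V$. The {\em weight} of a branch $P$ with respect to $(\theta,g)$ is
$$n(P)\cdot\ord_P\bar g ,$$
where $n(P)$ is the exponent of $\bar\theta$ in the residue field of $P$.

If a $Y$-step for $\fa$ meets $\nu$, then by \eqref{noteq} its base curve at $Y(\nu)$ is a branch. The weight of this branch with respect to $(\theta,x)$ is called the {\em weight of the step}.
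\end{defi}

\begin{prop}\label{weights}
Consider two consecutive $Y$-steps meeting $\nu$, with base curves $C,C'$ at $\nu$ and weights $B,B'$. Then $B'\le B$. If $C'$ does not dominate $C$, then $B'<B$.
\end{prop}

\begin{proof}
Let $S=Y(\nu)$ before the first step, and let $(z,\tau^\rho)$ be the step ideal at $S$. Between the two steps $Y(\nu)$ is a fixed free point $S'$ with divisor $H_\mu$, where $0<\mu\le\rho$. Put $\cO_\lambda=S_\lambda$ for $0\le\lambda<\mu$, and $\cO_\mu=S'$. All these points are dominated by $\nu$.

Many $X$-steps may occur between the two $Y$-steps, and for a while $H_\mu$ may be contracted to a closed point of $X$. We therefore keep track of the weights at a lower level $\lambda$, where they are still defined.

A {\em position} consists of a level $\lambda\le\mu$, a free point $R$ with boundary equation $\theta$ over which $\cO_\lambda$ is ruled, and an element $g\in\fm_R$. If $\lambda<\mu$, the axis is required to be a branch. There are two kinds of positions.

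$\diamond$ In an {\em open} position, $R$ is $X(\nu)$ before the latest $X$-step, $\fa R=(x,\theta^e)$, $g=x$, $\sigma<e$ and $c=0$.

$\diamond$ In a {\em closed} position, $R$ is $X(\nu)$ after the latest $X$-step, and $H_\lambda(g)=0$. The center of $H_\lambda$ on $R$ is then a curve.

All our positions will satisfy the following condition on the weights with respect to $(\theta,g)$:
\begin{itemize}
\item[$(*)$] Every branch has weight at most $B$. The inequality is strict for a branch other than the axis if $\lambda<\mu$, and for a vertical branch if $\lambda=\mu$.
\end{itemize}
We start with the open position at $\lambda=0$. It satisfies $(*)$ by Proposition \ref{fibre}(a), because $C$ has the greatest multiplicity. We show below how to continue from any position other than an open one at the level $\mu$. In a closed position $\fa$ is monomial at $S'$. So the second $Y$-step occurs in an open position at the level $\mu$, and there $(*)$ is the assertion.

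\smallskip
\noindent{\em Case 1: an open position at $\lambda_0<\mu$.}
We use the notation of \ref{zoom}. By $(*)$ and Proposition \ref{fibre}(a),
$$ni\le B\qquad\text{and}\qquad n_0l<B .$$
Pass to the level $\lambda=\min(\lambda_1,\mu)$, and let $\sigma=b/a$, $f$ and $c$ refer to $\cO_\lambda$ over $R$.

If $c=0$ and $\sigma<e$, we keep $(R,\theta,x)$ and put $\Phi=\bar x$ and $d=1$. Otherwise $R_{\sigma,c}$ is $X(\nu)$ after the $X$-step. We then replace $(R,\theta,x)$ by $(R_{\sigma,c},\theta',f-c)$, where $\theta'$ is the new boundary equation, so that $\theta$ is a unit times $\theta'^{\,a}$. In this case we put $\Phi=\bar x^a-c\bar\theta^b$ and $d=a$.

In both cases $\Phi\in F[\bar z]$ has degree $di$, and it equals the new $\bar g$ up to a unit. On each branch, the exponent of the new boundary equation is $1/d$ times the exponent of $\bar\theta$.

A horizontal branch is given by an irreducible factor $\pi$ of $\Phi$. Its residue field has degree $\deg\pi$ over $F$, so the exponent of $\bar\theta$ in it is at most $n\deg\pi$. Hence the weights of the horizontal branches add up to at most
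$$\frac nd\sum_\pi\deg\pi\cdot\ord_\pi\Phi\le ni\le B .$$
The leading coefficient of $\Phi$ has order $dl$ in $\bar w$. So the weight of a vertical branch is at most $(n_0/d)\cdot dl<B$.

If $\lambda=\mu$, or if the axis is a branch, we have reached a position satisfying $(*)$. If it is again open and below $\mu$, then $i$ has dropped, so this repeats only finitely often.

In the remaining case $\lambda=\lambda_1<\mu$ and $\bar f$ is non-constant on the axis. Thus $\bar\theta$ and $c_0$ are algebraically independent. We claim that
\begin{equation}\label{half}
[F:k(\bar\theta,c_0)]\le B/2 ,
\end{equation}
and we postpone the proof to the end.

Granting \eqref{half}, we go directly to the level $\mu$, where $\bar x=c_0$. The point $S'$ is ruled over $R$, and its only branch is vertical. We choose an open or a closed position at $S'$ by the same rule as above. The weight of the branch is $n_0\ord_{\bar w}c_0$ in the open case, and $(n_0/a)\ord_{\bar w}(\bar f-c)$ in the closed case. In both cases this is the product of the ramification index and the residue degree of the divisor $\{\bar w=0\}$ in the extension $F/k(\bar\theta,c_0)$. By \eqref{half} it is less than $B$.

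\smallskip
\noindent{\em Case 2: a closed position at $\lambda$.}
Let $(x,\theta^e)$ be the ideal at $R$ of the next $X$-step meeting $\nu$. Apply \ref{tri} to $\cO_\lambda$ over $R$. Case (iii) is impossible, since $\bar g$ is non-constant.

$\bullet$ Suppose that $\sigma>e$, or that we are in case (ii) with $\sigma=e$ or $c\ne0$. Then $\cO_\lambda$ dominates the new $X(\nu)$, and the center of $H_\lambda$ is still a curve. The field $L$ and the fibre are unchanged. We keep $g$. Up to a unit, $\theta$ is replaced by one of its roots, so the weights do not increase.

$\bullet$ Suppose that we are in case (ii) with $\sigma<e$ and $c=0$. If $\lambda<\mu$, then $H_\mu$ is contracted to the closed point of $R$. If $\lambda=\mu$, then a base curve through $S'$ is contracted to it. So by Lemma \ref{core} the divisor of $R$ is a boundary component of $X'$. If $\lambda<\mu$, the axis has the center $C$ on $S$. If $\lambda=\mu$, every branch has a curve as its center on $S'$. Hence Lemma \ref{divides} applies, and $\bar x$ divides $\bar g$. Replacing $g$ by $x$, we obtain an open position satisfying $(*)$.

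$\bullet$ Suppose finally that we are in case (i) with $\sigma\le e$. By \eqref{noteq} we have $\lambda<\mu$. Since $\cO_\lambda=R_{\sigma,c}$ with $\sigma>0$, the only component of $\{\bar g=0\}$ is $\{\bar y=0\}$. So this is the axis of $S_\lambda$. Its residue field is therefore $F=k(\bar\theta,c_0)$, where $c_0$ is the restriction of $\bar x$. Moreover $r(C)\le\lambda<\rho$. So $C$ has multiplicity at least two, and $B\ge2$. Thus \eqref{half} holds, and we pass to the level $\mu$ as at the end of Case 1.

\smallskip
\noindent{\em Proof of \eqref{half} in Case 1.}
We have $r(C)\le\lambda_1<\rho$. Let $Y'$ be the subdivision on which the first $Y$-step was performed. If the divisor of $S$ is a boundary component of $Y'$, then $\rho=\lceil r(C)\rceil$. So $\lambda_1\notin\Z$, and Lemma \ref{degree} gives \eqref{half}.

Otherwise the valuations $H_\lambda$ with $0<\lambda\le\rho$ lie in a wing $W_q$, over an open edge $E$ of $Y'$. Let $R^0$ be the free point of our initial position. The curve $C$ is contracted to its closed point. So the monomials of $X$ have proportional exponents in $u,v$, and $\cO_{Y,q}$ dominates $R^0$.

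The free points $R^0,\dots,R$ of our positions so far all have $H_\mu$ centered at their closed points. The axis of $S_{\lambda_0}$ is centered there as well, so none of them dominates $S$. By Lemma \ref{core}, the $X$-steps at those after $R^0$ were performed at boundary components of the models $X'$. They are therefore given by the ideals described in \ref{condY}. Thus $R^0,\dots,R$ is a path in the tree, and $Y'$ is adapted to all its ideals. We use the generators fixed there.

It follows that $H_{\lambda_1}$ lies on one of the graphs of Definition \ref{adapted}, say that of a linear function $r'$ on $E$. The graph of $r$ is among these graphs, and they are disjoint, so $r'\ge r$. If $r'$ were integral, it would be at least $\lceil r\rceil$ at both ends of $E$, and then $\lambda_1\ge\rho$. So there is a vertex of $E$ at which $r'$ takes a value $\lambda^*\notin\Z$. Let $S^*$ be a free point on the base curve over $q$ in this vertex.

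By adaptedness, each pair of generators along the path has the same initial forms at the divisor of $S^*_{\lambda^*}$ as at $H_{\lambda_1}$, and its two values compare in the same way. These data determine the path, so $S^*_{\lambda^*}$ dominates $R^0,\dots,R$ in turn. The field $F=k(\bar u,\bar v)$, the element $\bar\theta$ and the polynomial $\bar x$ are the same at both valuations. Hence Lemma \ref{degree}, applied to $S^*_{\lambda^*}$, gives \eqref{half}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Suppose that the algorithm does not stop. The Zariski--Riemann space is quasi-compact, and finitely many subdivisions are dominated by a single one. So no $\cU_s$ is the whole space. The complements of the $\cU_s$ form a decreasing sequence of non-empty closed sets. Their intersection is non-empty and closed, so it contains a valuation $\nu$ with residue field $k$.

Infinitely many $Y$-steps meet $\nu$. Otherwise all $Y_j$ with $j\ge j_0$, for some $j_0$, would be subdivisions of $Y_{j_0}$ near the center of $\nu$, and $\nu$ would lie in $\cU_s$ as soon as $X\ge Y_{j_0}$.

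The rank of $\nu$ does not decrease when we pass to a larger model. So from some stage on it has a constant value, the same on $X$ and on $Y$. We discard the earlier stages. The rank is not $0$ or $3$, because the zero set of a step ideal meets neither $U$ nor a triple point.

$\bullet$ {\em Rank one.} By Proposition \ref{weights}, the weights of the $Y$-steps meeting $\nu$ are eventually constant. From then on each base curve dominates the preceding one. So all of them dominate a fixed curve through some $Y_j(\nu)$. On the other hand, each of them is contracted to the closed point of $X(\nu)$, and eventually $X(\nu)$ dominates $Y_j(\nu)$. This is a contradiction.

$\bullet$ {\em Rank two.} Take a $Y$-step for $\fa$ that meets $\nu$. On a suitable subdivision, the center of $\nu$ is a point $q$ of a double curve whose edge maps injectively to $\Sigma_X$. Some monomial of $X$ is then non-constant on each base curve over $q$. So the free points of these curves belong to case (i) of \ref{base}. As in the proof of \eqref{noteq}, the vertices which the step creates over them are vertices of $X[\fa]$.

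After the step and a subdivision, $\nu$ is centered at a point $q'$ of a double curve whose edge $E$ projects injectively to the edge at $q$. We may assume that $E$ maps into an edge $E_X$ of a subdivision of $X[\fa]$. By what was just said, the linear map $E\to E_X$ is the identity on valuations. In particular it takes primitive vectors to primitive vectors, so it is unimodular. A smooth two-dimensional subcone of $E_X$ is an edge of a further subdivision of $X[\fa]$. The map to this subdivision is regular at $q'$ and has no exceptional divisor there, so it is a local isomorphism. Thus $\nu\in\cU_s$ at the end of the stage. This contradiction completes the proof. \qed

\subsection{Toroidalization and strong factorization}

\begin{cor}\label{toroidal}
Let $\varphi:X_1\dashrightarrow X_2$ be a birational map of smooth projective threefolds over $k$ that is an isomorphism on an open set $U$. Then there are sequences of blowups $X\to X_1$ and $Y\to X_2$, with smooth centers disjoint from $U$, such that $X$ and $Y$ are models of $U$ and $Y\to X$ is a toroidal morphism.
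\end{cor}

\begin{proof}
By (R1) and (R2) we may assume that $X_1$ and $X_2$ are models. Let $X$ and $Y$ be as in Theorem \ref{main}. Subdivide $X$ so that any two cones of $\Sigma_X$ meet in a common face. After subdividing $Y$, there are morphisms $X'\to Y\to X$, where $X'$ is a subdivision of $X$.

As $X$ is smooth, $Y$ is the blowup of the direct image $I$ of $\cO_Y(-E)$ for some effective boundary divisor $E$. The ideal $I$ is also the direct image of the pullback of $\cO_Y(-E)$ to $X'$, and so it is monomial. Hence $Y\to X$ is the toroidal modification given by a smooth subdivision $\Sigma_Y$ of $\Sigma_X$.
\end{proof}

The theorem of Tschinkel and Zhang \cite[Theorem 2]{TZ} states the following. {\em Two smooth fans with the same support in a lattice of rank three have a common refinement that is obtained from each of them by a sequence of smooth star subdivisions.} In rank two this is classical.

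\begin{thm}\label{strong}
Let $\varphi:X_1\dashrightarrow X_2$ be a birational map of smooth projective threefolds over an algebraically closed field of any characteristic, and let $U$ be an open set on which $\varphi$ is an isomorphism. Then $\varphi=\pi_2\circ\pi_1^{-1}$, where both morphisms $\pi_i:Z\to X_i$ are compositions of blowups of points and smooth curves disjoint from $U$.
\end{thm}

\begin{proof}
Let $Y\to X$ be as in the proof of Corollary \ref{toroidal}. It suffices to make $\Sigma_X$ and $\Sigma_Y$ equal by smooth star subdivisions. We treat the maximal cones of the original complex $\Sigma_X$ one at a time, as is done for weighted subdivisions in \cite{AP}.

On such a cone $\kappa$, the two current complexes induce smooth fans with support $\kappa$. By the theorem just quoted, we can make these fans equal by star subdivisions with centers in $\kappa$. We perform the same subdivisions on the whole complexes.

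Every cone of either complex is a join $\alpha*\beta$, where $\alpha$ is its intersection with $\kappa$. Our subdivisions replace it by the joins $\alpha'*\beta$, where $\alpha'$ runs through the cones of the final fan on $\kappa$ that lie in $\alpha$. The result depends only on this final fan. So the two complexes remain equal on all the cones treated before. In the end they coincide, and the corresponding toroidal modification of $X$ is the required $Z$.
\end{proof}

\begin{rem}
Only this last proof depends on \cite{TZ}. Using instead the weak factorization of toroidal maps \cite{AMR}, Corollary \ref{toroidal} gives weak factorization for projective threefolds in every characteristic.
\end{rem}

\section{Appendix}

\subsection{The ruling of a divisor}
We keep the notation of \ref{tri} and assume that $\cO$ is ruled.

A rational $3$-form $\omega$ has an initial form $\bar\omega\in\Omega^3_{K_H/k}$. Indeed, the logarithmic differentials along $H$, restricted to $H$, are canonically the differentials of degree zero of $K_H$, with $dh/h$ corresponding to $d\bar h/\bar h$. Toric modifications preserve logarithmic differentials. So if $H$ is monomial in parameters $(\tau,z)$ at a curve on which $w$ is a separating variable, then the initial form of $h\,d\tau\wedge dz\wedge dw$ is $\bar h\,d\bar\tau\wedge d\bar z\wedge d\bar w$.

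We take $\omega=d\theta\wedge dx\wedge dy$. On $\cO$ it has no zeros or poles outside $H$. Hence $\bar\omega$ generates the module of $3$-forms of $A(\cO)$.

The following lemma is a graded form of Abhyankar's ruledness theorem \cite{Ab}.

\begin{lem}\label{ruled}
The field $L$ is generated by homogeneous elements, and there is a homogeneous element $\xi$ with the following properties.
\begin{enumerate}[(a)]
\item $K_H=L(\xi)$, and $\bar\omega=\eta\wedge d\xi$ for some $\eta\in\Omega^2_{L/k}$.
\item Let $\cO=S_\lambda$ with $\lambda\notin\Z$, and suppose that the axis is not a branch. Then restriction to the axis is an isomorphism $L\to F$.
\end{enumerate}
\end{lem}

\begin{proof}
The local ring of the center of $H$ on $R_{\sigma,c}$ is regular of dimension two, and $\theta$ is a unit times a power of a parameter in it. A finite sequence of quadratic transforms of this ring leads to a ring whose order valuation is $H$. Take the last ring in the sequence in which $\theta$ has only one prime factor $\tau_1$. Let $(\tau_1,y_1)$ be parameters of this ring, and let $\kappa$ be its residue field.

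All later centers are intersection points of two components of $\{\theta=0\}$. So $H$ is monomial in $(\tau_1,y_1)$, and $K_H=\kappa(\bar\tau_1,\bar y_1)$. Thus $L=\kappa(\bar\tau_1)$, and we put $\xi=\bar y_1$. If $s$ lifts a separating variable of $\kappa$, then $\omega$ is a unit times a power of $\tau_1$ times $d\tau_1\wedge ds\wedge dy_1$. This proves (a).

In (b) the axis is a place of $L(\xi)$ over $L$. Homogeneous elements that are units at this place have integral degree, whereas $\bar z$ has degree $\lambda\notin\Z$. The degrees of $\bar\tau_1$ and $\xi$ generate the value group of $H$, and $\bar\tau_1$ is a unit at the place. So $\xi$ is not a unit there. The place is therefore $\xi=0$ or $\xi=\infty$, and its residue field is $L$.
\end{proof}

\subsection{Degenerate fibres}

\begin{proof}[Proof of Proposition \ref{fibre}]
(a) Choose a regular projective model of $\PP^1_L$ over $V$ on which $A(\cO)$ is the local ring of a closed point. It is obtained from $\PP^1_V$ by blowing up closed points, see \cite[Chapters 8 and 9]{Liu}. So its closed fibre is a tree of regular curves with normal crossings. This gives the first assertion.

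After an affine substitution over $L$ we may assume that $\xi$ is a coordinate on $\PP^1_V$. The horizontal part of the divisor of $\bar\omega$ is $-2\Xi$, where $\Xi$ is the section $\xi=\infty$. For a component $P$ of the closed fibre, let $\mu_P$ be its multiplicity and $\kappa_P$ its field of constants, and put
$$\alpha_P=(1+\ord_P\bar\omega)/\mu_P .$$
Take the component that meets $\Xi$ as the root of the tree. We claim that if $P$ is the parent of $Q$, then $\alpha_P<\alpha_Q$, and the residue field of $P\cap Q$ is $\kappa_Q$.

We check that this is preserved by a blowup with exceptional curve $E$. The field $\kappa_E$ is the residue field of the center, and also that of the new intersection points.

$\diamond$ If the center lies on a single component $P$ and not on $\Xi$, then $E$ is a child of $P$ and $\alpha_E=\alpha_P+1/\mu_P$.

$\diamond$ If the center is $P\cap\Xi$, then $\mu_P=1$, the curve $E$ becomes the parent of $P$, and $\alpha_E=\alpha_P-1$. All the fields involved equal the residue field of $V$.

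$\diamond$ If the center is $P\cap Q$, then $E$ is inserted between $P$ and $Q$. The number $\alpha_E$ is a weighted mean of $\alpha_P$ and $\alpha_Q$, and $\kappa_E=\kappa_Q$.

This proves the claim. Now let $P$ and $Q$ be two branches at $A(\cO)$, with $P$ the parent. The form $\bar\omega$ has order zero on both, so $\mu_P>\mu_Q$. Of two components that meet, the one created later has multiplicity at least that of the other. Hence $P$ was created by blowing up a point of $Q$, and the residue field of $P\cap Q$ equals $\kappa_P$ as well as $\kappa_Q$. Roots of $\bar\theta$ are algebraic over the residue field of $V$, so the three exponents agree.

(b) If the axis is a branch, this follows from (a). Otherwise, by Lemma \ref{ruled}(b), the ring $A(\cO)/(\bar z)$ is a discrete valuation ring of $L$ dominating $V$, and so it equals $V$. Hence the fibre has intersection number one with the axis.
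\end{proof}

\subsection{The degree estimate}

\begin{proof}[Proof of Lemma \ref{degree}]
The function $\bar f$ is non-constant and $\bar x$ does not vanish on the axis, so $S_\lambda$ is ruled over $R$. The axis is not a branch, because $\bar\theta$ and $\bar x$ remain algebraically independent on it. By Lemma \ref{ruled}(b),
$$[F:k(\bar\theta,c_0)]=[L:k(\bar\theta,\bar x)] .$$
Let $a\ge2$ be the denominator of $\lambda$. The nonzero homogeneous elements of $L$ are units along the axis, so they have integral degree. Hence $L\subset F(\bar z^a)$.

Write $\bar\theta=\vartheta^n$ with $\vartheta\in F$; then also $\vartheta\in L$. The algebraic closure of $k(\vartheta)$ in $F$ is stable under the action of $k^*$ given by the grading. So it is generated by one homogeneous element, of which $\vartheta$ is a power. By the maximality of $n$, it equals $k(\vartheta)$. In particular $d\vartheta\neq0$, so the extension $F/k(\vartheta)$ is regular. Therefore $F(\bar x)$ and $L$ are linearly disjoint over $k(\vartheta,\bar x)$, and
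$$[L:k(\bar\theta,\bar x)]=n\,[FL:F(\bar x)]\le n\,[F(\bar z^a):F(\bar x)]=ni/a\le ni/2 .\qedhere$$
\end{proof}

\begin{thebibliography}{AKMW}

\bibitem[Ab]{Ab} S.~Abhyankar, {\em On the valuations centered in a local domain}, Amer. J. Math. 78 (1956), 321--348.

\bibitem[AKMW]{AKMW} D.~Abramovich, K.~Karu, K.~Matsuki, J.~W{\l}odarczyk, {\em Torification and factorization of birational maps}, J. Amer. Math. Soc. 15 (2002), 531--572.

\bibitem[AMR]{AMR} D.~Abramovich, K.~Matsuki, S.~Rashid, {\em A note on the factorization theorem of toric birational maps after Morelli and its toroidal extension}, Tohoku Math. J. 51 (1999), 489--537; correction, ibid. 52 (2000), 629--631.

\bibitem[AT]{AT} D.~Abramovich, M.~Temkin, {\em Functorial factorization of birational maps for qe schemes in characteristic 0}, Algebra Number Theory 13 (2019), 379--424.

\bibitem[AP]{AP} K.~Adiprasito, I.~Pak, {\em All triangulations have a common stellar subdivision}, arXiv:2404.05930.

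\bibitem[CJS]{CJS} V.~Cossart, U.~Jannsen, S.~Saito, {\em Desingularization: invariants and strategy. Application to dimension 2}, Lecture Notes in Math. 2270, Springer, 2020.

\bibitem[CP]{CP} V.~Cossart, O.~Piltant, {\em Resolution of singularities of threefolds in positive characteristic I}, J. Algebra 320 (2008), 1051--1082.

\bibitem[Cu$_1$]{Cu1} S.~D.~Cutkosky, {\em Toroidalization of dominant morphisms of 3-folds}, Mem. Amer. Math. Soc. 190 (2007), no. 890.

\bibitem[Cu$_2$]{Cu2} S.~D.~Cutkosky, {\em Counterexamples to local monomialization in positive characteristic}, Math. Ann. 362 (2015), 321--334.

\bibitem[FKZ]{FKZ} H.~Flenner, S.~Kaliman, M.~Zaidenberg, {\em Birational transformations of weighted graphs}, in: Affine algebraic geometry, Osaka Univ. Press, 2007, 107--147.

\bibitem[Go]{Go} R.~Goward, {\em A simple algorithm for principalization of monomial ideals}, Trans. Amer. Math. Soc. 357 (2005), 4805--4812.

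\bibitem[Hi]{Hi} H.~Hironaka, {\em Characteristic polyhedra of singularities}, J. Math. Kyoto Univ. 7 (1967), 251--293.

\bibitem[KKMS]{KKMS} G.~Kempf, F.~Knudsen, D.~Mumford, B.~Saint-Donat, {\em Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem[Liu]{Liu} Q.~Liu, {\em Algebraic geometry and arithmetic curves}, Oxford Univ. Press, 2002.

\bibitem[TZ]{TZ} Yu.~Tschinkel, Zh.~Zhang, {\em Oda's conjecture in dimension 3}, arXiv:2612.15257.

\bibitem[W{\l}]{Wl} J.~W{\l}odarczyk, {\em Toroidal varieties and the weak factorization theorem}, Invent. Math. 154 (2003), 223--331.

\end{thebibliography}

\end{document}
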